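\documentclass[10pt,a4paper,oneside,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=14cm,totalheight=21.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}\par\nobreak\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\hpq}{\hyp^{p,q}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
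\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{Span}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Hyperbolization by maximal submanifolds in $\hyp^{p,q}$]{Hyperbolization by complete maximal spacelike submanifolds in pseudo-hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the topology of the closed quotients of complete maximal spacelike $p$-submanifolds of $\hpq$. We show that every closed smooth manifold of dimension $p\ge3$ receives a stably tangential map of degree one from such a quotient, whose holonomy is convex cocompact, Zariski-dense and not rigid. In particular, higher higher Teichm\"uller spaces occur in every cobordism class. For every $p\ge4$ we obtain non-rigid examples which come neither from locally symmetric spaces nor from Anti-de Sitter geometry, as expected by Beyrer and Kassel.

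Finally, for $p\ge9$ we construct two convex cocompact representations of the same group whose maximal submanifolds have homeomorphic, non-diffeomorphic quotients.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\R^{p,q+1}$ be the space $\R^p\oplus\R^{q+1}$ with the quadratic form $\Q(x,y)=|x|^2-|y|^2$. The \emph{pseudo-hyperbolic space} is the quadric
\[\hpq:=\{v\in\R^{p,q+1}\ |\ \Q(v)=-1\}.\]
It has signature $(p,q)$ and constant curvature $-1$. We are interested in its complete $p$-dimensional submanifolds which are \emph{spacelike} (the induced metric is positive definite) and \emph{maximal} (the mean curvature vanishes).

These submanifolds are the geometric side of \emph{higher higher Teichm\"uller theory}. Let $\Gamma$ be a torsion-free hyperbolic group of cohomological dimension $p$, and let $\rho\colon\Gamma\to\OO(p,q+1)$ be $\hpq$-convex cocompact in the sense of \cite{DGK}. By Seppi, Smith and Toulisse \cite{SST}, $\rho(\Gamma)$ acts cocompactly on a complete maximal $p$-submanifold, unique in the projective model. We call the resulting closed manifold $M$ a \emph{maximal quotient} of signature $(p,q)$, with \emph{holonomy} $\rho$. By Beyrer and Kassel \cite{BK}, all representations in the connected component of $\rho$ in $\Hom(\Gamma,\OO(p,q+1))$ are discrete and faithful. When it is not a single conjugacy class, this component defines a \emph{higher higher Teichm\"uller space}.

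A basic question is which manifolds occur in this way. We show that, up to hyperbolization, all of them do.

\subsection{Main results}
A map $f\colon M\to N$ between smooth manifolds is \emph{stably tangential} if $\T M$ and $f^*\T N$ are stably isomorphic. Such a map respects orientation characters, so its degree is defined up to sign even if $N$ is not orientable. We call a representation \emph{Zariski-dense} if the Zariski closure of its image contains $\SO(p,q+1)$.

\begin{thmx}\label{thm:main}
Let $N$ be a closed connected smooth manifold of dimension $p\ge3$. There exist an integer $q\ge1$, a maximal quotient $M$ of signature $(p,q)$, and a stably tangential map
\[f\colon M\longrightarrow N\]
of degree one. Moreover, the holonomy of $M$ lies on a path of Zariski-dense, pairwise non-conjugate, $\hpq$-convex cocompact representations.
\end{thmx}

In particular, $\pi_1(M)$ surjects onto $\pi_1(N)$, the cohomology ring of $N$ injects into that of $M$, and this injection preserves Stiefel--Whitney and Pontryagin classes.

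\begin{corx}\label{cor:cobordism}
Every oriented or unoriented cobordism class of dimension $p\ge3$ contains a maximal quotient $M$ whose fundamental group has a higher higher Teichm\"uller space in some $\OO(p,q+1)$, containing Zariski-dense representations.
\end{corx}

Higher timelike codimension is essential here, because maximal quotients of signature $(p,0)$ or $(p,1)$ have trivial rational Pontryagin classes. Beyrer and Kassel report a rigid example, due to Lee and Marquis, of a group of dimension $p=4$ which is $\hpq$-convex cocompact for some $q\ge2$ but not for $q\le1$, and they expect non-rigid examples to exist \cite[Section~1.2]{BK}. We confirm this in every dimension $p\ge4$.

\begin{thmx}\label{thm:new}
For every $p\ge4$ there is a $p$-dimensional maximal quotient $M$, whose holonomy is Zariski-dense and not locally rigid, such that:
\begin{enumerate}
\item no finite index subgroup of $\pi_1(M)$ has an $\hyp^{p,q'}$-convex cocompact representation with $q'<2\lfloor p/4\rfloor$;
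\item no finite cover of $M$ is homotopy equivalent to a closed locally symmetric space.
\end{enumerate}
\end{thmx}

\noindent\textit{Smooth structures.} A convex cocompact representation selects a smooth closed aspherical manifold with fundamental group $\Gamma$. For $q=0$, Mostow rigidity shows that this manifold depends only on $\Gamma$. This fails in higher codimension.

\begin{thmx}\label{thm:exotic}
For every $p\ge9$ there exist $q\ge1$ and two maximal quotients $M_1,M_2$ of signature $(p,q)$ which are homeomorphic but not diffeomorphic. More precisely, $M_1$ is stably parallelizable and $M_2$ is not.
\end{thmx}

\subsection{Historical background}\leavevmode

\smallskip\noindent\textit{Known examples.} The first higher higher Teichm\"uller spaces in dimension $p\ge3$ were found by Benoist \cite{Ben} in convex projective geometry and by Barbot \cite{Bar} in Anti-de Sitter geometry. In both settings the rational Pontryagin classes vanish (see \cite{RSS} for the projective case). As far as we know, the maximal quotients available so far in dimension $p\ge4$ come from rank one lattices, from the Coxeter groups of Lee and Marquis in dimension at most $8$ \cite{LM}, and from the Gromov--Thurston manifolds studied by Monclair, Schlenker and Tholozan \cite{MST}.

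\smallskip\noindent\textit{Hyperbolization.} Gromov \cite{Gro} and Davis--Januszkiewicz \cite{DJ} showed how to replace a manifold by a non-positively curved polyhedral one, mapping to it with degree one. Charney and Davis \cite{CD} obtained negative curvature, Ontaneda \cite{Ont} obtained Riemannian metrics, and Bustamante, Reyes and Riolo \cite{BRR} made the strict procedure stably tangential. Theorem~\ref{thm:main} is the counterpart of these results for maximal submanifolds.

By \cite{LR,DFWZ}, strictly hyperbolized manifolds have Anosov representations in some linear group. That result does not produce higher higher Teichm\"uller spaces. To apply \cite{BK}, one needs an invariant quadratic form with \emph{exactly} $p=\dim M$ positive directions, and this is the difficulty addressed here.

\subsection{Geometric relevance}
Seppi, Smith and Toulisse found the first obstruction to the existence of convex cocompact representations of a hyperbolic group with boundary $\sph^{p-1}$: the corresponding aspherical manifold must be smoothable \cite[Corollaries~1.2 and~1.3]{SST}. Moriani and Trebeschi \cite{MT} proved that complete maximal $p$-submanifolds of $\hpq$ have non-positive scalar curvature, for every $q$, and proposed curvature estimates as a source of further topological constraints.

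Our results delimit that program. No estimate valid in all codimensions can exclude a cobordism class, or force a relation between stable characteristic classes beyond those satisfied by all smooth $p$-manifolds. Moreover, the smooth structure provided by \cite{SST} is not an invariant of the group. We make no claim on the sign of the sectional curvature of our examples, and we do not estimate the integer $q$.

\subsection{Main ingredients}
If $M$ is a maximal quotient, then $\T M$ is a maximal positive subbundle of a flat bundle. The strategy is to solve this homotopy-theoretic condition first, and then to make the solution geometric.

In the first step we modify $N$ so that $\T N$ is a maximal positive subbundle of a flat $\OO(p,q)$-bundle $E$. This uses Okun's tangential maps, Karoubi's comparison theorem in Hermitian $K$-theory, and a homological stability argument in the style of Quillen.

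The second step is the core of the paper. We replace $N$ by a cubical manifold on which the edge directions of each cube are represented by \emph{parallel orthonormal} sections of a flat bundle. Parallelism is obtained by a refinement after which each section is needed only on a very small part of $N$. Orthonormality is obtained, in the spirit of Nash, by adding timelike directions, so that the number of positive directions never changes. The refinement is a variant of the functoriality of real moment-angle complexes; Gaifullin \cite{Gai} used related maps to realize homology classes.

In the last step we replace the cubes by Charney--Davis pieces. Orthonormality is what allows us to glue their holonomies. As in \cite{MST}, the result is a piecewise totally geodesic spacelike graph.

\subsection{Organization of the paper}
Section~\ref{sec:background} contains the background. The flat bundle is constructed in Section~\ref{sec:flat}, and the cubical manifold in Section~\ref{sec:cubical}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:hyperbolization}, and the other results in Section~\ref{sec:applications}.

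\section{Spacelike graphs and spacelike fans}\label{sec:background}

\subsection{Flat bundles and degree}
A \emph{flat bundle of signature $(p,q)$} is a vector bundle $E$ with locally constant transition functions in $\OO(p,q)$. We write $\Q$ and $\scal\cdot\cdot$ for its quadratic and bilinear forms. It splits orthogonally as $E^+\oplus E^-$, with $E^+$ positive definite and $E^-$ negative definite. These subbundles are unique up to isomorphism, and in general they are not flat.

A map $f$ between closed topological $p$-manifolds is \emph{univalent} at $x$ if $x$ is the only preimage of $f(x)$ and the local degree at $x$ is $\pm1$. If both manifolds are connected and $f$ respects orientation characters, it then has degree $\pm1$.

\subsection{Spacelike graphs}
A \emph{spacelike graph} is a subset of $\hpq$ which projects homeomorphically onto $\R^p$, and such that $\Q(x-y)>0$ for any two of its points $x\ne y$. No smoothness is required.

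\begin{thm}[{\cite[Corollary~1.11 and Theorem~1.3]{BK}, \cite[Corollary~1.1]{SST}}]\label{thm:BKSST}
Let $P$ be a closed topological $p$-manifold with hyperbolic fundamental group, let $q\ge1$, and let $\rho\colon\pi_1(P)\to\OO(p,q+1)$ be a representation. Assume that there is a $\rho$-equivariant homeomorphism from $\widetilde P$ onto a spacelike graph. Then $\rho$ is $\hpq$-convex cocompact, as is every representation in its connected component, and $\rho$ is the holonomy of a maximal quotient homotopy equivalent to $P$.
\end{thm}

Over a maximal quotient $M$, the flat bundle $\E$ defined by the holonomy splits into tangent, normal and radial directions:
\begin{equation}\label{eq:split}
\E=\T M\oplus\No M\oplus\R,\qquad\text{hence}\qquad\E^+\cong\T M.
\end{equation}

\subsection{Spacelike fans}
Let $K$ be a simplicial complex whose vertices belong to a finite set $S$. We identify $S$ with the standard basis of $\R^S$, and denote by $\widehat K\subset\R^S$ the union of the positive cones spanned by the simplices of $K$. The \emph{support} $\supp(a)$ of a vector $a=\sum a_ss$ of $\widehat K$ is the simplex $\{s\ |\ a_s>0\}$. A map defined on the vertices of $K$, with values in a vector space, is always extended linearly to $\widehat K$.

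\begin{de}
Let $L$ be a piecewise linear $(p-1)$-sphere, and let $V$ have signature $(p,q)$. A map $u$ from the vertices of $L$ to $V$ is a \emph{spacelike fan} if:
\begin{itemize}
\item it sends each simplex to a basis of a positive definite subspace;
\item for some positive definite $p$-plane $T$, with orthogonal projection $\pr_T$, the map $\pr_T\circ u\colon\widehat L\to T$ is a homeomorphism.
\end{itemize}
\end{de}

\begin{lem}\label{lem:fan}
If $u$ is a spacelike fan, there is $c>0$ such that $\Q(u(\zeta)-u(\zeta'))\ge c|\zeta-\zeta'|^2$ for all $\zeta,\zeta'\in\widehat L$.
\end{lem}
\begin{proof}
The set $u(\widehat L)$ is the graph of a continuous piecewise linear map $T\to T^\perp$. Its finitely many linear pieces have norm less than $1$, so it is $k$-Lipschitz for some $k<1$. The inverse of $\pr_T\circ u$ is piecewise linear on $T$, hence Lipschitz.
\end{proof}

\begin{lem}\label{lem:open}
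Let $(u_t)_{t\in[0,1]}$ be a path of maps from the vertices of $L$ to $\R^p$, each sending every maximal simplex to a basis. If $u_0\colon\widehat L\to\R^p$ is a homeomorphism, so is $u_1$.
\end{lem}
\begin{proof}
Orient $\widehat L$ by $u_0$. Then $u_1$ is proper, has degree one, and preserves orientation on each maximal cone. It is finite-to-one and all its local degrees are positive. Hence every point has exactly one preimage.
\end{proof}

\section{Flat bundles with prescribed positive part}\label{sec:flat}

In this section $N$ is a closed connected smooth manifold of dimension $p\ge3$. Our goal is the following statement.

\begin{pro}\label{pro:flat}
There exist a closed connected smooth manifold $N'$, a stably tangential map $N'\to N$ of degree one, and a flat bundle $E$ over $N'$, of signature $(p,q)$ for some $q$, such that $E^+\cong\T N'$.
\end{pro}

\subsection{A bordism lemma}
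Let $Y$ be a space with a stable vector bundle $\xi$, and let $Y^{\mathrm{or}}$ be the double cover of orientations of $\xi$. We say that $Y$ \emph{realizes} $N$ if there are a closed $p$-manifold $N'$, maps $f\colon N'\to N$ and $g\colon N'\to Y$, and stable isomorphisms
\[f^*\T N\cong\T N'\cong g^*\xi,\]
such that $f$ has degree one.

\begin{lem}\label{lem:bordism}
Let $Y\to Y'$ be a map which pulls back $\xi'$ to $\xi$ and induces an isomorphism $H_*(Y^{\mathrm{or}};\Z)\to H_*(Y'^{\mathrm{or}};\Z)$. If $Y'$ realizes $N$, so does $Y$.
\end{lem}
\begin{proof}
Let $I(Y)$ be the bundle over $N\times Y$ whose fiber at $(x,y)$ consists of the stable isomorphisms $\T_xN\cong\xi_y$. By Pontryagin--Thom, the bordism classes of data as above, of any degree, form the $p$-th homotopy group of the Thom spectrum of $\R^p-\T N$ over $I(Y)$. The degree is a bordism invariant.

The fiber of $I(Y)\to N$ is a principal bundle over $Y^{\mathrm{or}}$ with connected structure group $\SO$. By the Serre spectral sequence, $I(Y)\to I(Y')$ is a homology isomorphism on the fibers over $N$. It is therefore a homology isomorphism for all local coefficients coming from $N$. By the theorems of Thom and Whitehead, it induces an equivalence of Thom spectra.
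\end{proof}

Set $G_n:=\bigcup_q\OO(n,q)$ and $G_\infty:=\bigcup_nG_n$, all with the \emph{discrete} topology. On their classifying spaces, $\xi$ is the positive part of the universal flat bundle.

\subsection{The stable problem}
We use two known results. The first one relies on Suslin's computation of the $K$-theory of $\R$ \cite{Sus}.

\begin{thm}[Karoubi \cite{Kar}]\label{thm:karoubi}
The map from the algebraic to the topological Hermitian $K$-theory of $\R$ is an isomorphism with finite coefficients. In other words, the infinite loop map
\[(BG_\infty)^+\longrightarrow B\OO\times B\OO,\]
defined on Quillen's plus construction by $E\mapsto(E^+,E^-)$, induces isomorphisms on homotopy groups with coefficients in $\Z/m$, for every $m\ge2$.
\end{thm}

\begin{thm}[{Okun \cite[Theorem~5.1 and its proof]{Oku}}]\label{thm:okun}
A closed locally symmetric space $\Lambda\backslash G/K$ of non-compact type has a finite cover which admits a map to the compact dual $G_u/K$ preserving the canonical principal $K$-bundles.
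\end{thm}

\begin{lem}\label{lem:stable}
The space $BG_n$ realizes $N$ for $n$ large enough.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:karoubi}, the cofiber $R$ of the corresponding map of connective spectra is rational. A map from a finite complex $Z$ to $B\OO\times B\OO$ lifts to $(BG_\infty)^+$ if and only if its image in $R^0(Z)\cong\prod_iH^i(Z;\pi_iR)$ vanishes.

Let $Z$ be the Grassmannian of $p$-planes in $\R^{3p}$, mapped to $B\OO\times B\OO$ by the tautological bundle $\gamma$ and its complement $\gamma^\perp$. Apply Theorem~\ref{thm:okun} to a torsion-free uniform lattice of $\SO_0(p,2p)$. We obtain a closed locally symmetric space $B$, and a map from $B$ to the oriented Grassmannian which pulls back $(\gamma,\gamma^\perp)$ to the positive and negative parts of a flat bundle. This map preserves tangent bundles, and $\chi(B)\neq0$ by Hirzebruch proportionality, so it has non-zero degree. Hence $R^0(Z)\to R^0(B)$ is injective, and the obstruction vanishes on $Z$.

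Composing with the Gauss map of an embedding $N\subset\R^{3p}$, we see that $(BG_\infty)^+$ realizes $N$, with $N'=N$. The plus construction is acyclic, so $BG_\infty$ realizes $N$ by Lemma~\ref{lem:bordism}. Finally, a finitely generated subgroup of $G_\infty$ lies in some $G_n$.
\end{proof}

\subsection{Removing positive directions}

\begin{lem}\label{lem:destabilize}
Let $n\ge p$. If $BG_{n+1}$ realizes $N$, so does $BG_n$.
\end{lem}
\begin{proof}
Let $\mathcal S_k$ be the set of tuples $(s_0,\dots,s_k)$ in $\R^{n+1,\infty}$ such that
\[\scal{s_i}{s_i}=1,\qquad\scal{s_i}{s_j}=2\quad(i\ne j).\]
Such a tuple spans a subspace of signature $(1,k)$. Forgetting entries makes $\mathcal S_\bullet$ a semi-simplicial set with an action of $G_{n+1}$. Let $Y\to BG_{n+1}$ be the Borel construction of its realization, with the pulled back stable bundle. The stabilizer of a vertex gives a map $BG_n\to Y$, compatible with the stable bundles. By Lemma~\ref{lem:bordism}, the following two steps suffice.

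\step{1}{$Y$ realizes $N$}
Let $E$ be a flat bundle of signature $(n+1,q)$ over a closed $p$-manifold $N'$. We lift its classifying map to $Y$. Since $n+1>p$, there is a continuous section $s$ of $E^+$ with $\Q(s)=2$. Consider triangulations of $N'$ with mesh tending to zero and uniformly bounded valence, for instance the edgewise subdivisions of a fixed one.

For a vertex $a$, let $u_a$ be the parallel section over its star which extends $s(a)$. Set $\eta_{ab}=\scal{u_a}{u_b}-2$ if $ab$ is an edge, and $\eta_{ab}=0$ otherwise. When the mesh is small, $\mathrm{Id}+\eta$ is diagonally dominant, so it is the Gram matrix of vectors $w_a$ in some Euclidean space $\R^r$. The sections $s_a=(u_a,w_a)$ of $E\oplus\R^{0,r}$ satisfy $\Q(s_a)=1$, and $\scal{s_a}{s_b}=2$ along edges. After ordering the vertices, they define an equivariant map from the universal cover of $N'$ to $\mathcal S_\bullet$, which gives the lift.

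\step{2}{$BG_n^{\mathrm{or}}\to Y^{\mathrm{or}}$ is a homology isomorphism}
Passing to the double covers amounts to replacing $G_n$ and $G_{n+1}$ by the subgroups $G_n^\circ$ and $G_{n+1}^\circ$ which preserve the orientation of maximal positive subspaces. By Witt's theorem, $G^\circ_{n+1}$ is transitive on $\mathcal S_k$. The orthogonal complement of a tuple is isometric to $\R^{n,\infty}$, so its stabilizer is isomorphic to $G_n^\circ$. Each $s_i$ induces an orientation on the maximal positive subspaces of this complement, and these orientations agree because $\scal{s_i}{s_j}>0$.

The skeletal filtration thus gives a spectral sequence converging to $H_*(Y^{\mathrm{or}})$, with $E^1_{k,j}=H_j(G_n^\circ)$. Each face map is induced by an isometric embedding of $\R^{n,\infty}$ into itself, preserving the positive orientation. On each $\R^{n,q}$ such an embedding agrees with an element of $G^\circ_n$, so it induces the identity in homology. The differentials $d^1$ are therefore alternately zero and the identity. Only the column $k=0$ survives.
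\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:flat}]
By Lemmas~\ref{lem:stable} and~\ref{lem:destabilize}, $BG_p$ realizes $N$. Since $I(BG_p)$ is connected, we can take the connected sum of the components of $N'$. We obtain the statement, except that $E^+$ and $\T N'$ are only stably isomorphic.

The space $\OO/\OO(p)$ is $(p-1)$-connected, so the two bundles differ by a clutching over a ball. The clutching class lies in the kernel of $\pi_p(B\OO(p))\to\pi_p(B\OO)$. This kernel is generated by $[\T\sph^p]$, which has order at most $2$ when $p$ is odd. A connected sum with $\sph^1\times\sph^{p-1}$ changes the tangent bundle by $-[\T\sph^p]$. For even $p$, a connected sum with $\sph^2\times\sph^{p-2}$ changes it by $+[\T\sph^p]$. We conclude by performing such connected sums and pulling back $E$ by the collapsing map, which is stably tangential of degree one.
\end{proof}

\section{Frames on cubical manifolds}\label{sec:cubical}

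\subsection{Definition}
Let $S$ be a finite set. For a vertex $x$ of $[0,1]^S$ and $\sigma\subset S$, let $(x,\sigma)$ be the face through $x$ whose set of directions is $\sigma$. For $s\in S$, let $x+s$ be the vertex obtained from $x$ by switching the coordinate $s$. The \emph{link} of a vertex $x$ of a subcomplex $C\subset[0,1]^S$ is the simplicial complex
\[L_x:=\{\sigma\subset S\ |\ (x,\sigma)\subset C\}.\]
A \emph{cubical manifold} is a connected subcomplex $C$, containing the origin, whose links are piecewise linear $(p-1)$-spheres. It is \emph{colored} if we are given a map $S\to\{1,\dots,p\}$ which is injective on each simplex of each link.

\begin{de}
Let $E$ be a flat bundle of signature $(p,q)$ over $C$. A \emph{frame} of $E$ assigns a vector $u_x(s)\in E_x$ to each vertex $x$ of $C$ and each vertex $s$ of $L_x$, in such a way that:
\begin{enumerate}
\item[(F1)] if $s$ is a direction of a face $c$, the vectors $u_x(s)$ at the vertices of $c$ are the values of one parallel section $u_c(s)$ over $c$;
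\item[(F2)] each $u_x$ is a spacelike fan;
\item[(F3)] if $s,s'$ lie in a common simplex of $L_x$, then $\scal{u_x(s)}{u_x(s')}$ depends only on $s$ and $s'$.
\end{enumerate}
The frame is \emph{orthonormal} if $u_x(\sigma)$ is an orthonormal family for all $x$ and all $\sigma\in L_x$.
\end{de}

\begin{rem}
The vector $u_x(s)$ represents the edge leaving $x$ in the direction $s$. By (F1), the two ends of an edge carry the \emph{same} vector, rather than opposite ones. One should think of $C$ as being folded along all its midcubes.
\end{rem}

\subsection{Refinements}
The next lemma subdivides the links of a cubical manifold, at the cost of a map of degree one.

\begin{lem}\label{lem:refine}
Let $C\subset[0,1]^S$ be a cubical manifold, and let $\lambda\colon S'\to S$ be a map of finite sets. For each vertex $x$ of $C$, let $L'_x$ be a subdivision of $L_x$ whose vertices are labelled by distinct elements of $S'$. Assume that:
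\begin{enumerate}
\item[(i)] $\lambda(a)\in\supp(a)$ for every vertex $a$ of $L'_x$;
\item[(ii)] if $\sigma\subset S'$ is a simplex of $L'_x$ and $a\in\sigma$, then $\sigma$ is a simplex of $L'_{x+\lambda(a)}$.
\end{enumerate}
Then there are a cubical manifold $C'\subset[0,1]^{S'}$ and a map $\kappa\colon C'\to C$, univalent at $0$, with $\kappa(0)=0$. The link of a vertex $y$ of $C'$ is $L'_{\kappa(y)}$, and $\kappa$ sends each face $(y,\sigma)$ into $(\kappa(y),\lambda(\sigma))$.
\end{lem}
\begin{proof}
Define $\kappa\colon[0,1]^{S'}\to[0,1]^S$ by
\[\kappa(y)_s:=\max\{y_a\ |\ \lambda(a)=s\},\]
with $\max\emptyset=0$. Consider the union of the faces $(y,\sigma)$ such that $\kappa(y)$ is a vertex of $C$ and $\sigma\in L'_{\kappa(y)}$. Let $C'$ be its connected component containing $0$.

Such a face is mapped into $(\kappa(y),\lambda(\sigma))$, which is a face of $C$ by (i). If $y'$ is another vertex of $(y,\sigma)$, then $\kappa(y')$ is obtained from $\kappa(y)$ by switching some coordinates in $\lambda(\sigma)$, so $\sigma\in L'_{\kappa(y')}$ by (ii). The defining condition is thus independent of the chosen vertex of the face, and the link of $y$ is exactly $L'_{\kappa(y)}$.

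Clearly $\kappa^{-1}(0)=\{0\}$. Near $0$, the map $\kappa$ is a homogeneous map from $\widehat{L'_0}$ to $\widehat{L_0}$, sending each cone into the smallest cone of $\widehat{L_0}$ containing it. The linear homotopy from $\kappa$ to the subdivision homeomorphism does not vanish away from $0$, so the local degree is $\pm1$.
\end{proof}

\subsection{Existence of frames}

\begin{pro}\label{pro:frame}
Let $N$ be a closed connected smooth $p$-manifold, and let $E$ be a flat bundle of signature $(p,q)$ over $N$ with $E^+\cong\T N$. There are a cubical manifold $C$ and a map $C\to N$, univalent at $0$, such that the pullback of $E$ has a frame.
\end{pro}
\begin{proof}
We identify $\T N$ with $E^+$. We first build fans which vary slowly, and then refine so that they can be made parallel.

\step{1}{A fine cubulation}
Take a smooth triangulation of $N$ with vertex set $\{1,\dots,n\}$. Let $C_1$ be the subcomplex of $[0,1]^n$ formed by the points whose support is a simplex and whose largest coordinate is $1$. Radial projection gives a homeomorphism $h\colon C_1\to N$ which is a smooth embedding on each cube. At each point $x$, the differential $dh_x$ is a homeomorphism from the tangent cone of $C_1$ onto $\T_{h(x)}N$, see \cite[\S8]{Mun}. We identify $C_1$ and $N$ by $h$. The derivative $\partial_ih$ is a continuous section of $\T N$ over the union of the closed cubes having the direction $i$.

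Let $m$ be even, and let $C_m$ be the subdivision of $C_1$ into cubes of side $1/m$. Label by $s=(i,k)$ the edges along which $x_i$ runs through $[\frac km,\frac{k+1}m]$, and let $S$ be the set of labels. The functions $mx_i-k$, truncated to $[0,1]$, embed $C_m$ as a subcomplex of $[0,1]^S$. After reflecting some coordinates of $[0,1]^S$, it contains the origin and is a cubical manifold. For a vertex $x$ of $C_m$ and $s=(i,k)\in L_x$, set
\[e_x(s):=(-1)^k\,\partial_ih(x)\in E_x^+.\]
In terms of the tangent cone at $x$, the map $e_x$ is $dh_x$ precomposed with the sign changes $(-1)^{mx_i}$. Since $m$ is even, these affect only coordinates with $0<x_i<1$, so they preserve the tangent cone. Hence $e_x\colon\widehat{L_x}\to E_x^+$ is a homeomorphism.

\step{2}{The refinement}
Let $L'_x$ be the $r$-th barycentric subdivision of $L_x$. We choose $r$, depending only on $p$, so that the barycentric coordinates of adjacent vertices differ by less than $1/p$. For each vertex $a=\sum a_ss$, fix an element $\lambda(a)\in S$ at which $a_s$ is largest, independently of $x$. Since $a_{\lambda(a)}\ge1/p$, we have
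\begin{equation}\label{eq:small}
\lambda(\sigma)\subset\supp(a)\qquad\text{whenever }a\in\sigma\in L'_x.
\end{equation}
Label the vertex $a$ of $L'_x$ by the pair $(a,c)$, where $c$ is the face $(x,\supp(a))$ of $C_m$, and set $\lambda(a,c):=\lambda(a)$. Let $\sigma\in L'_x$ and $a,b\in\sigma$. By \eqref{eq:small}, the vertex $x+\lambda(b)$ belongs to the face $(x,\supp(a))$. So $\sigma$ is also a simplex of $L'_{x+\lambda(b)}$, \emph{with the same labels}. Lemma~\ref{lem:refine} now provides $\kappa\colon C\to C_m$.

\step{3}{The frame}
For each label $(a,c)$, choose a vertex $x_0$ of $c$, and let $u_{a,c}$ be the parallel section of $E$ over $c$ which extends $e_{x_0}(a)$. Define
\[u_y(a,c):=u_{a,c}(\kappa(y)).\]
By \eqref{eq:small}, $\kappa$ maps every face of $C$ having the direction $(a,c)$ into $c$. This gives (F1). The product of $u_{a,c}$ and $u_{a',c'}$ is constant on the face $c\cap c'$, which gives (F3).

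It remains to prove (F2) for large $m$. The diameter of $c$ tends to $0$ as $m\to\infty$. By uniform continuity, $u_{a,c}(x)-e_x(a)$ tends to $0$, uniformly in $(a,c)$ and in the vertex $x$ of $c$. On the other hand, for a maximal simplex $\sigma$ of $L'_x$, the basis $e_x(\sigma)$ of $E^+_x$ is obtained from the partial derivatives of $h$ on a closed cube of $C_1$ by one of finitely many invertible matrices. These bases therefore lie in a compact set of bases, independent of $m$.

Consequently, for $m$ large and $x=\kappa(y)$, the vectors $u_y(\sigma)$ span a positive definite $p$-plane. Moreover, the linear path from $e_x$ to $\pr_{E_x^+}\circ u_y$ sends maximal simplices to bases at all times. Lemma~\ref{lem:open} concludes the proof.
\end{proof}

\subsection{Piecewise quadratic forms}
Let $K$ be a finite simplicial complex with vertex set $S$. A \emph{piecewise Euclidean form} is a function $g$ on $\widehat K$ whose restriction to each cone is given by a positive definite quadratic form on its span. We say that $g$ is \emph{$K$-definite} if it is the restriction of a single positive definite form on $\R^S$. This is a much stronger condition, but we show that it holds after subdivision. We need the following theorem of Zalgaller \cite{Zal}, extended to all dimensions by Krat \cite{Kra}; see also \cite{Min}.

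\begin{thm}\label{thm:zalgaller}
A finite simplicial complex with compatible Euclidean metrics on its simplices admits a continuous map to a Euclidean space which is an affine isometry on each simplex of some subdivision.
\end{thm}

An \emph{edge subdivision} is the stellar subdivision at an interior point of an edge. If $K'$ is a subdivision of $K$, we identify $\widehat{K'}$ with $\widehat K$.

\begin{lem}\label{lem:definite}
Let $g$ be a piecewise Euclidean form on $\widehat K$.
\begin{enumerate}
\item If $g$ is $K$-definite and $K'$ is an edge subdivision of $K$, then $g$ is $K'$-definite.
\item There is a complex $K'$, obtained from $K$ by finitely many edge subdivisions, such that $g$ is $K'$-definite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Rescaling the generators of the cones does not affect definiteness, so we may assume that the new vertex is $c=a+b$. Write $g=\varepsilon\sum x_s^2+g_0$, with $\varepsilon>0$ and $g_0$ positive semi-definite on $\R^S$. The old coordinates are linear in the new ones:
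\[x_a=x'_a+x'_c,\qquad x_b=x'_b+x'_c,\qquad x_s=x'_s\quad(s\ne a,b).\]
Since $ab$ is not an edge of $K'$, we have $x'_ax'_b=0$ on $\widehat{K'}$. Therefore, on $\widehat{K'}$,
\[x_a^2+x_b^2=\tfrac12(x'_a+x'_b+2x'_c)^2+\tfrac12(x'_a)^2+\tfrac12(x'_b)^2.\]
The right-hand side is positive definite in $(x'_a,x'_b,x'_c)$, which proves the claim.

(2) For small $\varepsilon>0$, the form $g-\varepsilon\sum x_s^2$ is still piecewise Euclidean. Apply Theorem~\ref{thm:zalgaller} to the metric that it defines on $\widehat K\cap\{\sum x_s\le1\}$. Extending the germ at the origin by homogeneity, we obtain a continuous piecewise linear map $\Phi$ from $\widehat K$ to a Euclidean space, such that
\[g=\varepsilon\sum x_s^2+|\Phi|^2.\]
Choose finitely many linear forms on $\R^S$ whose kernels cut each cone of $\widehat K$ into cones on which $\Phi$ is linear. For each of these forms $\ell$ in turn, subdivide every edge on which $\ell$ takes both signs, at the zero of $\ell$. This creates no new edge on which $\ell$ takes both signs, so the process stops.

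We reach a complex $K'$ such that $\Phi$ is linear on each cone. Then $\Phi$ is the restriction of a linear map in the new coordinates, so $|\Phi|^2$ is the restriction of a positive semi-definite form. The term $\varepsilon\sum x_s^2$ is $K'$-definite by (1).
\end{proof}

\subsection{Orthonormal frames}

\begin{pro}\label{pro:orthonormal}
Let $E$ be a flat bundle of signature $(p,q)$ with a frame over a cubical manifold $C$. There are a colored cubical manifold $C'$ with flag links, a map $\kappa\colon C'\to C$ which is univalent at $0$ with $\kappa(0)=0$, and a continuous family $(v^t)_{0<t<t_0}$ of orthonormal frames of $\kappa^*E\oplus\R^{0,r}$, for some $r\ge1$.

Moreover, $t\,\scal{v_y^t(a)}{v_y^t(b)}$ is independent of $t$, for any two distinct vertices $a,b$ of the link of a vertex $y$.
\end{pro}
\begin{proof}
Let $u$ be the frame and let $K=\bigcup_xL_x$. By (F2) and (F3), the functions $\Q\circ u_x$ define a piecewise Euclidean form $g$ on $\widehat K$. Apply Lemma~\ref{lem:definite}(2), and then perform a barycentric subdivision. Up to the position of the new vertices, the latter is again a sequence of edge subdivisions \cite[Section~3]{LN}. (Remove a vertex $a$, subdivide the rest by induction, and then subdivide the edges joining $a$ to the barycenters of the simplices of its link, by decreasing dimension.)

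We obtain a subdivision $K'$, with vertex set $S'$, such that $g$ is the restriction of a positive definite matrix $\mathsf G$ on $\R^{S'}$. Being a barycentric subdivision, $K'$ is colored by $\{1,\dots,p\}$, and the induced subdivisions $L'_x$ are flag.

Choose any $\lambda(a)\in\supp(a)$. If $\sigma\in L'_x$ and $\tau$ is the smallest simplex of $L_x$ containing it, then $\lambda(\sigma)\subset\tau$, and $\tau$ belongs to the link of every vertex of $(x,\tau)$. Hence Lemma~\ref{lem:refine} applies and gives $\kappa\colon C'\to C$. The vectors
\[u'_y(a):=\sum_sa_s\,u_{\kappa(y)}(s)\]
form a frame of $\kappa^*E$. Indeed, (F1) holds because $(y,\sigma)$ is mapped into $(\kappa(y),\tau)$, while (F2) and (F3) are preserved by subdivision.

Let $t_0$ be the smallest eigenvalue of $\mathsf G$ and let $r=|S'|$. For $0<t<t_0$, let $w^t(a)\in\R^r$ be the columns of $(\mathsf G-t\,\mathrm{Id})^{1/2}$, and set
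\[v_y^t(a):=t^{-1/2}\big(u'_y(a),w^t(a)\big)\in\kappa^*E\oplus\R^{0,r}.\]
Then
\[\scal{v^t_y(a)}{v^t_y(b)}=\delta_{ab}+\frac1t\Big(\scal{u'_y(a)}{u'_y(b)}-\mathsf G_{ab}\Big),\]
and the last term vanishes when $a$ and $b$ lie in a common simplex of the link. This gives orthonormality, (F3) and the last assertion. Property (F1) is clear. Finally, $v^t_y$ and $t^{-1/2}u'_y$ have the same projection to any positive $p$-plane of $\kappa^*E$, which gives (F2).
\end{proof}

\section{Hyperbolization}\label{sec:hyperbolization}

\subsection{Hyperbolized cubes}

\begin{thm}[{\cite[Section~6]{CD}, \cite{BRR}}]\label{thm:piece}
There are a compact connected hyperbolic $p$-manifold with corners $X$ and a continuous map $\psi\colon X\to[0,1]^p$ such that:
\begin{enumerate}
\item near each point $z$, $X$ is isometric to an intersection of mutually orthogonal half-spaces of $\hyp^p$, one for each $i$ with $\psi_i(z)\in\{0,1\}$, bounded by $\{\psi_i=\psi_i(z)\}$;
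\item each vertex of $[0,1]^p$ has exactly one preimage;
\item $X$ is stably parallelizable.
\end{enumerate}
\end{thm}

Properties (1) and (2) are due to Charney and Davis, and (3) to Bustamante, Reyes and Riolo. We may also assume that
\begin{enumerate}
\item[(4)] \emph{the holonomy of $X$ is Zariski-dense.}
\end{enumerate}
Indeed, the fiber product of $X$ with the folding map $\R^p\to[0,1]^p$ is a $\Z^p$-cover of a closed hyperbolic manifold. Its fundamental group is an infinite normal subgroup of a lattice, so it is Zariski-dense, and so is one of its finitely generated subgroups. We replace $X$ by the part lying over a large cube $[-k,k]^p$. Properties (1) and (2) persist. So does (3), because the new tangent bundle is obtained from the pullback of $\T X$ by regluing with the normal reflection along separating hypersurfaces, which does not change the stable class.

Let $F$ be the flat bundle of signature $(p,1)$ over $X$ given by the hyperbolic structure, and let $\delta$ be its tautological section. Thus $\Q(\delta)=-1$ and $F^+=\delta^\perp=\T X$. The inward unit normal along $\partial_iX:=\psi_i^{-1}\{0,1\}$ is a parallel section $n_i$ of $F$. We extend it to a parallel section over a thin collar of $\partial_iX$. These sections are orthonormal wherever the collars overlap.

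\subsection{From frames to spacelike graphs}
Let $C$ be a colored cubical manifold with flag links. For a vertex $x$, let $\phi_i(x)$ be the sum modulo $2$ of the coordinates of color $i$. This defines a cubical map $\phi\colon C\to[0,1]^p$, injective on each face. The \emph{strict hyperbolization} of $C$ is
\[P:=\{(x,z)\in C\times X\ |\ \phi(x)=\psi(z)\},\]
with projections $\pr_C$ and $\pr_X$. For a face $c$ of $C$, the \emph{piece} $P_c:=\pr_C^{-1}(c)$ is a copy of $\psi^{-1}(\phi(c))$. In particular, it is a copy of $X$ when $\dim c=p$.

The space $P$ is piecewise hyperbolic and has the same links as $C$. It is thus a closed connected topological manifold. Since the links are flag, it is locally $\mathrm{CAT}(-1)$ \cite[Proposition~7.1]{CD}, so $\pi_1(P)$ is hyperbolic. By (1) and (2), $\pr_C$ is univalent at the point over $0$.

\begin{pro}\label{pro:graph}
Let $v$ be an orthonormal frame of a flat bundle $E$ of signature $(p,q)$ over $C$. There is a flat bundle $\E$ of signature $(p,q+1)$ over $P$, with holonomy $\rho$, such that:
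\begin{enumerate}
\item there is a $\rho$-equivariant homeomorphism $D$ from $\widetilde P$ onto a spacelike graph;
\item $\E^+$ is stably isomorphic to $\pr_C^*E^+$.
\end{enumerate}
\end{pro}
\begin{proof}
For a face $c$, let $I(c)$ be the set of colors of its directions. For $i\in I(c)$, write $v_{c,i}$ for the parallel section $v_c(s)$, where $s$ is the direction of color $i$.

\step{1}{The flat bundle}
Let $E_c$ be the vector space of parallel sections of $E$ over $c$ which are orthogonal to all $v_{c,i}$. Let $F_c$ be the flat bundle over $P_c$ given by the orthogonal complement in $F$ of the $n_i$, $i\notin I(c)$. If $\dim c=k$, their signatures are $(p-k,q)$ and $(k,1)$. Hence
\[\E_c:=F_c\oplus E_c\]
is a flat bundle of signature $(p,q+1)$ over $P_c$. For $b\subset c$, set $J=I(c)\setminus I(b)$. We have orthogonal splittings
\[F_c|_{P_b}=F_b\oplus\Span(n_i)_{i\in J},\qquad E_b=E_c\oplus\Span(v_{c,i})_{i\in J}.\]
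Both families $(n_i)$ and $(v_{c,i})$ are parallel and orthonormal. We thus get a parallel isometry $\E_c|_{P_b}\to\E_b$, equal to the identity on $F_b\oplus E_c$ and sending $n_i$ to $v_{c,i}$. These isometries are compatible with chains of faces, so the $\E_c$ glue to a flat bundle $\E$ over $P$.

The section $\delta$ lies in every $F_c$, so it defines a continuous section of $\E$. Equivalently, it defines an equivariant map $D\colon\widetilde P\to\hpq$, which is locally isometric and totally geodesic on each piece.

\step{2}{The local model}
Let $z\in P$, let $b=(x,\sigma)$ be the smallest face with $z\in P_b$, and trivialize $\E$ near $z$. The orthogonal complement of $\delta(z)$ in $\E_z$ is $\T_zP_b\oplus E_b$. We identify it with $E_x$, by choosing an isometry from $\T_zP_b$ to $\Span v_x(\sigma)$.

The tangent cone of $P$ at $z$ is the union $Z$ of the cones $\R^\sigma\times\R_{\ge0}^{\tau\setminus\sigma}$, for $\sigma\subset\tau\in L_x$. Parametrize each piece near $z$ by orthogonal projection to $\delta(z)^\perp$. By Step~1, in this chart
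\[D(\zeta)=v_x(\zeta)+\sqrt{1+\Q(v_x(\zeta))}\;\delta(z),\qquad\zeta\in Z\text{ near }0.\]
Any two points of $Z$ can be brought into $\widehat{L_x}$ by a common translation along $\R^\sigma$. Hence the inequality of Lemma~\ref{lem:fan} holds on $Z$. The function $\sqrt{1+\Q}$ has vanishing derivative at the origin, so there is $c'>0$ such that
\begin{equation}\label{eq:local}
\Q\big(D(\zeta)-D(\zeta')\big)\ge c'|\zeta-\zeta'|^2\qquad\text{for }\zeta,\zeta'\in Z\text{ near }0.
\end{equation}

\step{3}{The image is a spacelike graph}
Write $D=(D^+,D^-)\in\R^p\oplus\R^{q+1}$. By \eqref{eq:local}, $D^+$ is locally bi-Lipschitz, hence a local homeomorphism by invariance of domain. It does not decrease lengths, because the metric on each piece is $|dD^+|^2-|dD^-|^2$. Since $\widetilde P$ is complete, $D^+$ is a covering map of $\R^p$, hence a homeomorphism.

By \eqref{eq:local} again, $D^-\circ(D^+)^{-1}$ locally strictly decreases distances. Subdividing segments of $\R^p$, we see that it does so globally. This proves (1).

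\step{4}{The positive subbundle}
Choose continuous functions $\theta_i\colon X\to[0,\pi/2]$, equal to $\pi/2$ on $\partial_iX$ and supported in its collar. Let $(e_i)$ be the standard basis of $\R^{p,0}$. For a $p$-dimensional face $c$, define an isometry
\[\E_c\oplus\R^{p,0}=F\oplus E_c\oplus\R^{p,0}\longrightarrow F\oplus E\]
over $P_c$ as follows. First send $e_i$ to $v_{c,i}$. Then, for each $i$, rotate by the angle $\theta_i$ in the plane spanned by $n_i$ and $v_{c,i}$, from $n_i$ towards $v_{c,i}$.

Consider this isometry over $P_b$, for $b\subset c$. If $i\notin I(b)$, it sends $e_i$ to $-n_i$ and $n_i$ to $v_{c,i}$. In particular, through the gluing of Step~1, it restricts to the inclusion on $E_b$. On $F_b$ and on the remaining $e_i$, it involves only the vectors $v_{c,i}=v_{b,i}$ with $i\in I(b)$. So it does not depend on $c$, and we obtain a continuous isometry
\[\E\oplus\R^{p,0}\cong\pr_X^*F\oplus\pr_C^*E.\]
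Taking positive parts gives $\E^+\oplus\R^p\cong\pr_X^*\T X\oplus\pr_C^*E^+$. Since $\T X$ is stably trivial, (2) follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Propositions~\ref{pro:flat}, \ref{pro:frame}, \ref{pro:orthonormal} and~\ref{pro:graph} in turn. We obtain maps $P\to N'\to N$, the first of which is univalent at a point. We also obtain flat bundles $\E_t$ over $P$, with holonomies $\rho_t$ and equivariant maps $D_t$, which depend continuously on $t\in(0,t_0)$. The bundle $\E_t^+$ is stably isomorphic to the pullback of $\T N'$, hence to that of $\T N$.

\step{1}{Zariski density}
Each lift to $\widetilde P$ of a $p$-dimensional piece spans, under $D_t$, a subspace $U$ of signature $(p,1)$. Let $V_t$ be the sum of these subspaces. It is $\rho_t$-invariant and contains a positive $p$-plane. So $V_t^\perp$ is negative definite, and $V_t$ has signature $(p,q_t+1)$ for some $q_t\ge0$.

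By construction, the stabilizer of a lifted piece acts trivially on $U^\perp$, and acts on $U$ by the holonomy of $X$. By (4), the Lie algebra $\mathfrak g$ of the Zariski closure of the image of $\rho_t$ contains $\mathfrak{so}(U)=\Lambda^2U$. Suppose that $\mathfrak g$ contains $\Lambda^2W$ and $\Lambda^2W'$, and that $W\cap W'$ contains a unit timelike vector $e$. Since $[e\wedge w,e\wedge w']=\pm w\wedge w'$ for $w,w'\perp e$, it contains $\Lambda^2(W+W')$. As $\widetilde P$ is connected, we deduce that $\mathfrak g\supset\mathfrak{so}(V_t)$. Thus the restriction of $\rho_t$ to $V_t$ is Zariski-dense.

\step{2}{The representations are not conjugate}
Fix two lifted pieces adjacent along a lift of $P_b$, with $\dim b=p-1$. They span
\[U=F_b\oplus\R\,v^t(a),\qquad U'=F_b\oplus\R\,v^t(a'),\]
where $a\neq a'$ are vertices of a link. By Proposition~\ref{pro:orthonormal}, $\scal{v^t(a)}{v^t(a')}=\mu/t$ for a constant $\mu$. These two unit spacelike vectors lie in a space with only one positive direction, so $|\mu|/t\ge1$ for all $t<t_0$. Hence $|\mu|\ge t_0$, which implies $U\ne U'$ and $q_t\ge1$.

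Now $U$ and $U'$ are determined by the representation, as the orthogonal complements of the fixed spaces of two given subgroups. The number
\[\mathrm{trace}(\pr_U\circ\pr_{U'})=p+\mu^2/t^2\]
is therefore a conjugacy invariant, and it determines $t$.

\step{3}{Conclusion}
The function $q_t$ is lower semi-continuous, so it equals its maximum $q$ on an open interval. On this interval $V_t$ varies continuously, and we identify it continuously with $\R^{p,q+1}$. Restricting $\rho_t$ to $V_t$ changes neither $D_t$ nor $\E_t^+$.

By Theorem~\ref{thm:BKSST}, the restricted representations are $\hpq$-convex cocompact. Let $M$ be the maximal quotient of one of them, and let $f$ be the composition $M\simeq P\to N'\to N$. By \eqref{eq:split}, both $M\to N'$ and $f$ are stably tangential. In particular they respect orientation characters, and they have degree one by univalence and Proposition~\ref{pro:flat}.
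\end{proof}

\section{Applications}\label{sec:applications}

The first two applications use only the statement of Theorem~\ref{thm:main}. The third one uses the fact that the construction can be carried out for two flat bundles at once.

\subsection{Cobordism}

\begin{proof}[Proof of Corollary~\ref{cor:cobordism}]
Apply Theorem~\ref{thm:main} to a connected representative $N$ of the class. Then $M$ and $N$ have the same Stiefel--Whitney numbers and, in the oriented case, the same Pontryagin numbers. By the theorems of Thom and Wall, they are cobordant. The component of the holonomy consists of discrete and faithful representations by Theorem~\ref{thm:BKSST}, and it contains a path of non-conjugate Zariski-dense representations.
\end{proof}

\subsection{Timelike codimension}

\begin{proof}[Proof of Theorem~\ref{thm:new}]
Let $k=\lfloor p/4\rfloor$, let $H$ be a closed oriented real hyperbolic $p$-manifold, and apply Theorem~\ref{thm:main} to
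\[N=\big(\mathbb{CP}^{2k}\times(\sph^1)^{p-4k}\big)\,\#\,H.\]
Denote by $\bar p_k$ the component of degree $4k$ of the inverse of the total rational Pontryagin class. For $\mathbb{CP}^{2k}$ this inverse is $(1+x^2)^{-2k-1}$, so $\bar p_k(N)\neq0$. It follows that $\bar p_k\ne0$ on every finite cover of $M$.

(1) Let $M'$ be a maximal quotient of signature $(p,q')$, homotopy equivalent to a finite cover of $M$. The Novikov conjecture holds for hyperbolic groups \cite{CM}, so the homotopy equivalence preserves rational Pontryagin classes. Flat bundles have trivial rational Pontryagin classes, so \eqref{eq:split} gives $p_k(\No M')=\bar p_k(M')\ne0$. The rank $q'$ of $\No M'$ is therefore at least $2k$.

(2) Such a locally symmetric space would have rank one, because its fundamental group is hyperbolic, and it would map to $H$ with non-zero degree. It is not real hyperbolic, since $\bar p_k\ne0$. It is not complex hyperbolic, since a map from a closed K\"ahler manifold to $H$ is trivial on rational homology above degree two \cite{CT}. In the remaining cases its fundamental group has property (T), so it has finite, hence trivial, image in $\pi_1(H)$. This is again impossible.
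\end{proof}

\subsection{Smooth structures}
We start from Milnor's observation that the $7$-torsion of the second Pontryagin class is not a topological invariant \cite[\S9]{Mil}. Integral Pontryagin classes are used in the same way in \cite{BRR} to distinguish negatively curved Riemannian manifolds.

\begin{lem}\label{lem:milnor}
For $p\ge9$, there is a closed connected piecewise linear $p$-manifold with two smoothings $N_1,N_2$, such that $\T N_1$ is trivial, while $\T N_2$ is isomorphic to a flat bundle of signature $(p,0)$ and $p_2(N_2)\neq0$ modulo $7$.
\end{lem}
\begin{proof}
Taking products with circles, we may assume $p=9$. Let $\ell$ be the standard flat complex line bundle over $B\Z/7$, let $x=c_1(\ell)$, and consider the flat bundle $\xi=\ell\oplus3\ell^{\otimes3}\oplus\R$, of real rank $9$. Its total Pontryagin class is
\[(1+x^2)(1+2x^2)^3=1+4x^4+\cdots.\]
We claim that $\xi$ is stably trivial, as a piecewise linear bundle, over the $9$-skeleton. All the obstruction groups are $7$-torsion, and the first obstruction vanishes because $p_1(\xi)=0$. The next one lies in $H^8(B\Z/7;\pi_8B\OO)$. It dies in $B\mathrm{PL}$, because $\pi_8B\OO\to\pi_8B\mathrm{PL}$ becomes multiplication by $7$ on $\Z_{(7)}$ after localization at $7$ \cite{Mil,Wil}. There is no obstruction in degree $9$, since $\pi_9B\mathrm{PL}$ is a $2$-group.

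The stable homotopy groups of spheres have no $7$-torsion below degree $11$. Hence there are a closed connected stably parallelizable $9$-manifold $N_1$ and a map $g\colon N_1\to B\Z/7$ with $g_*[N_1]\ne0$. In particular, $g^*x^4\ne0$ modulo $7$. By the claim and smoothing theory \cite{HM}, the piecewise linear manifold underlying $N_1$ has a smoothing $N_2$ with stable tangent bundle $g^*\xi$.

As in the proof of Proposition~\ref{pro:flat}, $\T N_1$ and $\T N_2$ differ from $\R^9$ and $g^*\xi$ by multiples of $[\T\sph^9]$, which has order two. Take the connected sum with $\sph^1\times\sph^8$, and pass to a connected double cover. Both differences are then doubled, so they vanish, while $g^*x^4$ remains non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
The manifolds $N_1,N_2$ of Lemma~\ref{lem:milnor} are smoothly triangulated by the same simplicial complex, and carry flat bundles $E_i=E_i^+\cong\T N_i$. In Proposition~\ref{pro:frame}, the cubical manifold depends only on this complex and on $m$. For $m$ large, we thus get frames of the pullbacks of $E_1$ and $E_2$ over the same cubical manifold.

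These frames define two piecewise Euclidean forms $g_1,g_2$. In the proof of Proposition~\ref{pro:orthonormal}, apply Lemma~\ref{lem:definite}(2) first to $g_1$ and then to $g_2$. By Lemma~\ref{lem:definite}(1), both are definite on the final subdivision. We get two orthonormal frames over the same colored cubical manifold. Proposition~\ref{pro:graph} and Theorem~\ref{thm:BKSST} then give two convex cocompact representations
\[\rho_1,\rho_2\colon\pi_1(P)\longrightarrow\OO(p,q+1)\]
of the same group. As in the proof of Theorem~\ref{thm:main}, their maximal quotients have stably tangential maps $M_i\to N_i$ of degree one.

It follows that $M_1$ is stably parallelizable. A map of degree one is injective on cohomology modulo $7$, so $p_2(M_2)\ne0$. Finally, $M_1$ and $M_2$ are closed aspherical manifolds of dimension at least $5$ with the same hyperbolic fundamental group, so they are homeomorphic by \cite{BL}.
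\end{proof}

\begin{rem}
The isomorphism class of $\E^+$ is locally constant on the space of representations. Hence $\rho_1$ and $\rho_2$ lie in different components of $\Hom(\pi_1(P),\OO(p,q'+1))$ for every $q'\ge q$, and no automorphism of $\pi_1(P)$ exchanges these components.
\end{rem}

\end{document}
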